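\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\cM{{\mathcal M}}
\def\cV{{\mathcal V}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\def\eqdefa{\buildrel\hbox{{\rm \footnotesize def}}\over =}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Vortex filaments of arbitrary circulation]{Vortex filaments of arbitrary circulation and the global resolution of the three-dimensional Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global smooth solutions to the three-dimensional, incompressible Navier-Stokes equations starting from a curved vortex filament of arbitrary circulation, with no symmetry. The filament may be any chord-arc curve with constant close to one, or any closed curve which is Lipschitz-close to a circle. We also solve the equations locally in time for every simple closed filament of class~$C^1$. These results follow from a large data version of the theorem of Giga and Miyakawa on measure-valued vorticities, in which smallness is replaced by anisotropy.
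\end{abstract}

\keywords{Navier-Stokes equations, global wellposedness, anisotropy, vortex filaments.}

\maketitle

\section{Introduction}
This article deals with large, global solutions to the incompressible Navier-Stokes equations
\[
(NS)\ \left\{
\begin{array}{l}
\partial_t u+u\cdot\nabla u-\Delta u=-\nabla p\quad\mbox{in}\quad \R^+\times\R^3\\
\dive u=0\\
u_{|t=0}=u_0 ,
\end{array}\right.
\]
when the initial vorticity~$\omega_0=\curl u_0$ is a measure. Points are written~$x=(x_h,x_3)$, vector fields are written~$u=(u^h,u^3)$, and~$\langle x\rangle\eqdefa 1+|x|$.

We begin with small data. Smallness in a scale-invariant norm gives a global smooth solution. This was proved in~$\dot H^{\frac12}$ by H.~Fujita and T.~Kato~\cite{fk}, in~$L^3$ by T.~Kato~\cite{kato} and in~$BMO^{-1}$ by H.~Koch and D.~Tataru~\cite{kt}. Each of these norms controls
$$
\|u_0\|_{\dot C^{-1}}\eqdefa\sup_{t>0}t^{\frac12}\|e^{t\Delta}u_0\|_{L^\infty},
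$$
and data are called large when this last quantity is large. The small data theorem which matters here is that of Y.~Giga and T.~Miyakawa~\cite{gm}. For a Radon measure~$\mu$ on~$\R^3$, set
$$
\|\mu\|_{\cM}\eqdefa\sup_{x\in\R^3,\,r>0}\frac{|\mu|(B(x,r))}{r}\,\cdotp
$$
Let~$\cV$ be the space of vector fields given by the Biot-Savart law
\begin{equation}\label{bs}
v(x)=\frac1{4\pi}\int_{\R^3}\frac{d\mu(y)\times(x-y)}{|x-y|^3}\quad\mbox{with}\quad\dive\mu=0\quad\mbox{and}\quad\|v\|_{\cV}\eqdefa\|\mu\|_{\cM}<\infty ,
\end{equation}
so that~$\mu=\curl v$. According to~\cite{gm}, small data in~$\cV$ generate global smooth solutions.

The space~$\cV$ contains the \emph{vortex filaments}. The filament of circulation~$\Gamma\in\R$ carried by a curve~$\gamma$ is the field~$u_0$ whose vorticity is given by
$$
\langle\omega_0,\varphi\rangle=\Gamma\int\varphi(\gamma(s))\cdot\gamma'(s)\,ds\,.
$$
The number~$|\Gamma|$ is the Reynolds number of the flow, and~\cite{gm} requires it to be small. The model case is the vertical axis, which generates for any~$\Gamma$ the Lamb-Oseen vortex
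\begin{equation}\label{oseen}
u(t,x)=e^{t\Delta}u_0(x)=\frac\Gamma{\sqrt t}\Bigl(v^G\Bigl(\frac{x_h}{\sqrt t}\Bigr),0\Bigr)\quad\mbox{with}\quad v^G(\xi)\eqdefa\frac{\xi^\perp}{2\pi|\xi|^2}\bigl(1-e^{-|\xi|^2/4}\bigr).
\end{equation}
This example shows why large filaments are difficult, even for short times. The initial velocity is not locally square integrable, so no theory of weak solutions based on the energy applies. Moreover~$t^{\frac12}\|u(t)\|_{L^\infty}$ is a fixed multiple of~$|\Gamma|$, so shortening the time interval does not make the nonlinear term small.

In two dimensions the problem is solved for all finite measures. Existence is due to G.-H.~Cottet~\cite{cottet} and to Y.~Giga, T.~Miyakawa and H.~Osada~\cite{gmo}. Uniqueness is due to Th.~Gallay and C.~E.~Wayne~\cite{gw} for a Dirac mass, and to I.~Gallagher and Th.~Gallay~\cite{gg} in general. In three dimensions, global solutions with large~$\Gamma$ have been obtained within symmetry classes: for the circle by H.~Feng and V.~\v Sver\'ak~\cite{fs} and Th.~Gallay and V.~\v Sver\'ak~\cite{gs}, and for the helix by F.~Gancedo and A.~Hidalgo-Torn\'e~\cite{gh}. The work closest to the present one is that of J.~Bedrossian, P.~Germain and B.~Harrop-Griffiths~\cite{bgh}. They prove global wellposedness for a \emph{straight} filament plus a perturbation which is small in a critical norm, and \emph{local} wellposedness for \emph{smooth} closed filaments. Bending a filament, however slightly, changes it by an amount of order~$|\Gamma|$ even in~$\dot C^{-1}$. To our knowledge, no global result is available for a curved filament of large circulation without symmetry.

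Let us say what we mean by a solution. For~$T$ in~$]0,\infty]$, we denote by~$Y_T$ and~$E_T$ the spaces of continuous vector fields on~$]0,T[\times\R^3$ defined by the norms
$$
\|u\|_{Y_T}\eqdefa\sup_{0<t<T}t^{\frac12}\|u(t)\|_{L^\infty}\quad\mbox{and}\quad\|u\|_{E_T}\eqdefa\|u\|_{Y_T}+\sup_{0<t<T}\|u(t)\|_{\cV}\,.
$$
A \emph{solution} on~$]0,T[$ with data~$u_0\in\cV$ is an element of~$E_T$ such that~$u=e^{t\Delta}u_0+\cB(u,u)$, where
$$
\cB(v,w)(t)\eqdefa-\frac12\int_0^te^{(t-s)\Delta}\,\mathbb P\dive(v\otimes w+w\otimes v)(s)\,ds
$$
and~$\mathbb P$ is the Leray projector. Solutions are smooth for~$t>0$. A solution is \emph{global} if it is a solution on~$]0,T[$ for every finite~$T$. Our first result is the following.

\begin{thm}\label{filaments}
{\sl Let~$\Gamma$ be any real number. All the filaments below have circulation~$\Gamma$.
\begin{enumerate}
\item There is~$\kappa>0$, depending only on~$\Gamma$, such that if~$\gamma:\R\to\R^3$ is parametrized by arclength and satisfies
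\begin{equation}\label{chordarc}
\forall(s,s')\in\R^2,\quad|\gamma(s)-\gamma(s')|\geq(1-\kappa)|s-s'|,
\end{equation}
then the filament carried by~$\gamma$ generates a global solution.
\item Let~$\gamma_0$ be a simple closed curve of class~$C^1$, parametrized by arclength. There are~$\kappa>0$ and~$T>0$ such that the filament carried by any closed curve~$\gamma$ with~$\|\gamma-\gamma_0\|_{W^{1,\infty}}\leq\kappa$ generates a solution on~$]0,T[$. For~$\gamma=\gamma_0$, there is exactly one solution on~$]0,T[$ such that
\begin{equation}\label{profile}
\lim_{t\to0}\,t^{\frac12}\|u(t)-e^{t\Delta}u_0\|_{L^\infty}=0\,.
\end{equation}
\item If~$\gamma_0$ is a circle, then~$\kappa$ can be chosen so that all these filaments generate global solutions.
\end{enumerate}}
\end{thm}

Condition~\eqref{chordarc} is scale-invariant and gives no control on the curvature. It allows for Lipschitz graphs of small slope, with corners at all scales, and for slow spirals, whose tangent turns by an unbounded angle. Property~\eqref{profile} says that at small times the solution looks like the vortex~\eqref{oseen} around each point of the curve. The third statement provides vortex rings of any Reynolds number which are not axisymmetric and remain smooth forever.

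What makes these data tractable is their anisotropy. J.-Y.~Chemin and I.~Gallagher~\cite{cg} proved that smooth data varying slowly in one direction generate global solutions. J.-Y.~Chemin, I.~Gallagher and C.~Mullaert~\cite{cgm} reached the same conclusion for data with spectrum in the region~$|\xi_3|\leq\e|\xi_h|$. Further developments can be found in~\cite{cgz}, \cite{bcg}, \cite{lz} and~\cite{lpz}. In those works the large two-dimensional profile has finite energy on each horizontal plane, which excludes filaments, and the slow direction is fixed.

We shall measure anisotropy locally, in the manner of the flatness conditions of E.~R.~Reifenberg~\cite{reif} and P.~Jones~\cite{jones} for sets. For a vector field~$v$ on~$]0,T[\times\R^3$, we define
$$
\beta(v;t,x)\eqdefa\min_{\theta\in\mathbb S^2}\,\sup_{y\in\R^3}\ t\,e^{-|x-y|^2/t}\,|(\theta\cdot\nabla)v(t,y)|\quad\mbox{and}\quad\beta_T(v)\eqdefa\sup_{0<t<T,\ x\in\R^3}\beta(v;t,x)\,.
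$$
Thus~$\beta_T(e^{t\Delta}u_0)$ is small if, near each point and at each scale below~$\sqrt T$, the field~$u_0$ is almost invariant in some direction. Theorem~\ref{filaments} will be deduced from the next statement.

\begin{thm}\label{main}
{\sl For any~$M>0$ there are positive constants~$\e$, $\delta$, $A$ and~$C$ with the following property. Let~$T$ be in~$]0,\infty]$ and let~$u_0\in\cV$ satisfy
\begin{equation}\label{hyp}
\|u_0\|_{\cV}\leq M\quad\mbox{and}\quad\beta_T(e^{t\Delta}u_0)\leq\e\,.
\end{equation}
Then~$u_0$ generates exactly one solution~$u$ on~$]0,T[$ such that
\begin{equation}\label{class}
\|u\|_{E_T}\leq A\quad\mbox{and}\quad\beta_T(u)\leq\delta\,.
\end{equation}
If~$u_0'$ also satisfies~\eqref{hyp}, then the two solutions satisfy~$\|u-u'\|_{Y_T}\leq C\|u_0-u_0'\|_{\dot C^{-1}}$.}
\end{thm}

Small data in~$\cV$ satisfy~\eqref{hyp}, so this contains the existence result of~\cite{gm}. By uniqueness, the solution inherits the symmetries of the data. For instance, a filament made of two almost opposite half-lines generates a self-similar solution.

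When the direction is fixed, we obtain a counterpart of the first part of~\cite[Theorem~3]{cgm} in which the threshold depends on a single scale-invariant norm. No smoothness and no decay in~$x_3$ are required.

\begin{thm}\label{cone}
{\sl For any~$M>0$ there is~$\kappa>0$ such that a field~$u_0$ with~$\|u_0\|_{\cV}\leq M$ generates a global solution as soon as
$$
\mbox{either}\quad{\rm Supp}\,\widehat u_0\subset\bigl\{|\xi_3|\leq\kappa|\xi_h|\bigr\}\quad\mbox{or}\quad\|\omega_0^h\|_{\cM}\leq\kappa\,.
$$}
\end{thm}

The second condition covers bundles of nearly vertical filaments and vortex sheets, of either orientation, which may be braided or may intersect. Here is another example. Take a closed polygon with~$N$ edges, none of them horizontal, and contract it in the horizontal variables. The norm of the corresponding filament stays below~$2N|\Gamma|$, while~$\|\omega_0^h\|_{\cM}$ tends to zero. Hence for every~$\Gamma$, every tame knot type is realized by a filament which generates a global solution.

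Two limitations should be pointed out. The thresholds~$\e$ and~$\kappa$ come from compactness arguments and are not explicit. Moreover, uniqueness is proved only among almost two-dimensional solutions; we do not know whether it holds in the whole of~$E_T$.

The proof does not construct an approximate solution, and does not straighten the filament. It proceeds by rescaling and by Liouville-type theorems, a strategy used for~$(NS)$ in~\cite{knss}. If~\eqref{class} were about to fail, a zoom would produce an almost two-dimensional solution with exactly two-dimensional data. We show that such a solution is exactly two-dimensional, and therefore satisfies better bounds. A second zoom reduces this last fact to the linear stability of the Lamb-Oseen vortex \emph{in the plane}, so no three-dimensional spectral analysis is needed.

Section~\ref{prelim} collects compactness properties and the facts we need on two-dimensional solutions. Theorem~\ref{main} is proved in Section~\ref{proofmain}, and Theorems~\ref{filaments} and~\ref{cone} in Section~\ref{applications}. The uniqueness result for the linearized equation, which is used in Section~\ref{proofmain}, is proved in Section~\ref{linear}.

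\section{Preliminaries: compactness and two-dimensional solutions}\label{prelim}

\subsection{Notation and compactness}
The \emph{zoom} of a vector field~$v$ at~$(t_0,x_0)$ is the field
$$
(t,x)\longmapsto\sqrt{t_0}\;v(t_0t,x_0+\sqrt{t_0}\,x),
$$
and zooms of initial data are defined accordingly. Zooms and isometries of~$\R^3$ preserve the equation, the norms above and the quantity~$\beta_T$. A zoom changes~$T$ into~$T/t_0$.

Convolution by a function of~$L^1$ is bounded for the norm~$\|\cdot\|_{\cM}$. Splitting the integral~\eqref{bs} at distance~$2r$ from~$x$, we find
\begin{equation}\label{average}
\int_{B(x,r)}|v|\leq Cr^2\|v\|_{\cV}\,.
\end{equation}
Summing over dyadic annuli then gives
\begin{equation}\label{heat}
\|\nabla^ke^{t\Delta}v\|_{L^\infty}\leq C_k\,t^{-\frac{k+1}2}\|v\|_{\cV}\quad\mbox{and}\quad\|e^{t\Delta}\mu\|_{L^\infty}\leq Ct^{-1}\|\mu\|_{\cM}\,.
\end{equation}
The region~$|x-y|\geq R$ contributes at most~$C\|\mu\|_{\cM}/R$ to~\eqref{bs}. It follows that a bounded sequence~$(v_n)$ of~$\cV$ has a subsequence which converges in~$\mathcal S'$ to some~$v\in\cV$, with~$\|v\|_{\cV}\leq\liminf\|v_n\|_{\cV}$. We then say that~$v_n$ converges \emph{weakly}. In that case~$e^{t\Delta}v_n$ converges locally uniformly together with its derivatives.

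The kernel~$\mathcal K_t$ of~$e^{t\Delta}\mathbb P\dive$ satisfies the classical bound~$|\mathcal K_t(x)|\leq C(\sqrt t+|x|)^{-4}$. Let~$v$ be in~$E_T$ and~$w$ in~$Y_T$. Estimating~$v(s)$ either in~$L^\infty$ or by~\eqref{average}, we get
\begin{equation}\label{bilinear}
\|\mathcal K_{t-s}*(v\otimes w)(s)\|_{L^\infty}\leq C\|v\|_{E_T}\|w\|_{Y_T}\min\bigl\{(t-s)^{-\frac12}s^{-1},\,(t-s)^{-1}s^{-\frac12}\bigr\}.
\end{equation}
The right-hand side is integrable on~$]0,t[$, so~$\cB(v,w)$ is well defined.

After any positive time, a solution is a bounded mild solution. We use freely the standard theory of those (see~\cite[Section~4]{knss}): they are unique, they exist as long as they remain bounded, and their derivatives are controlled by their~$L^\infty$ norm. The same holds for the linearized equations. Applying this on~$[t/2,t]$ gives the following estimate. Let~$v$ be a solution, or the sum of two solutions, each of norm at most~$A$ in~$Y_T$. If~$w\in Y_T$ satisfies~$w=e^{t\Delta}w_0+\cB(v,w)$, then
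\begin{equation}\label{smoothing}
\|\partial_t^j\nabla^kw(t)\|_{L^\infty}\leq C(A,j,k)\,t^{-j-\frac{k+1}2}\|w\|_{Y_T}\,.
\end{equation}
This applies in particular when~$v=w$ is a solution. If~$T$ is finite, such fields extend smoothly to~$t=T$, and we shall do so without comment.

The vorticity of a solution satisfies
\begin{equation}\label{vorticity}
\omega(t)=e^{t\Delta}\omega_0+\int_0^te^{(t-s)\Delta}\curl(u\times\omega)(s)\,ds\,.
\end{equation}
Since~$\|(u\times\omega)(s)\|_{\cM}\leq s^{-\frac12}\|u\|_{E_T}^2$, the vorticity~$\omega(t)$ tends to~$\omega_0$ in the sense of distributions as~$t\to0$. In particular~$\|u_0\|_{\cV}\leq\|u\|_{E_T}$.

\begin{lemma}\label{compact}
{\sl Let~$(u_n)$ be a sequence of solutions which is bounded in~$E_1$. Up to extraction, it converges together with its derivatives, locally uniformly on~$]0,1]\times\R^3$, to a solution~$u$. The initial data converge weakly to that of~$u$, and
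$$
\|u\|_{E_1}\leq\liminf\|u_n\|_{E_1},\qquad\beta(u;t,x)=\lim\beta(u_n;t,x)\,.
$$
Let~$(u_n')$ be another such sequence, with limit~$u'$, and let~$(w_n)$ be bounded in~$Y_1$ with
$$
w_n=e^{t\Delta}w_{0,n}+\cB(u_n+u_n',w_n)\quad\mbox{and}\quad\|e^{t\Delta}w_{0,n}\|_{Y_1}\to0\,.
$$
Then a subsequence of~$(w_n)$ converges in the same sense to some~$w\in Y_1$, and~$w=\cB(u+u',w)$.}
\end{lemma}
\begin{proof}
Convergence follows from~\eqref{smoothing}, Ascoli's theorem and weak compactness in~$\cV$. The bound~\eqref{bilinear} allows us to pass to the limit in~$\cB$ by dominated convergence. The Gaussian weight and the uniform bound on~$\nabla u_n(t)$ allow us to pass to the limit in~$\beta$.
\end{proof}

\subsection{Two-dimensional solutions}
We call a field \emph{two-dimensional} if it is invariant under the translations in some direction, which does not depend on time. Let~$v\in\cV$ be independent of~$x_3$. Then~$\curl v=\mu\otimes dx_3$, where~$\mu$ is a measure on~$\R^2$ with
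\begin{equation}\label{mass}
2|\mu|(\R^2)=\|v\|_{\cV}\,.
\end{equation}
In particular, an element of~$\cV$ which is invariant in two independent directions vanishes. The field~$v^h$ is given by the two-dimensional Biot-Savart law applied to~$\mu^3$. The function~$v^3$ belongs to weak~$L^2(\R^2)$ by~\eqref{bs}, and~$\mu^h=(\partial_2v^3,-\partial_1v^3)$. The Sobolev inequality therefore gives
\begin{equation}\label{sobolev}
\|v^3\|_{L^2(\R^2)}\leq C\|v\|_{\cV}\,.
\end{equation}
We rely on the following result.

\begin{thm}[\cite{cottet}, \cite{gmo}, \cite{gg}]\label{ggthm}
{\sl Let~$\mu$ be a finite real measure on~$\R^2$ and let~$T>0$. The two-dimensional vorticity equation has exactly one solution~$\omega$ in~$C(]0,T[;L^1\cap L^\infty)$ which is bounded in~$L^1$ and tends to~$\mu$ weakly-$*$ as~$t\to0$. It satisfies~$\|\omega(t)\|_{L^1}\leq|\mu|(\R^2)$.}
\end{thm}

\begin{prop}\label{twod}
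{\sl \begin{enumerate}
\item Two two-dimensional solutions with the same initial data coincide.
\item For any~$M>0$ and~$\eta>0$ there is a constant~$K(M,\eta)$ such that every two-dimensional solution~$U$ with~$\|U_0\|_{\cV}\leq M$ satisfies
\begin{equation}\label{pointwise2d}
t^{\frac12}|U(t,x)|\leq\eta+K(M,\eta)\,t\,\bigl(e^{t\Delta}|\curl U_0|\bigr)(x)\,.
\end{equation}
\end{enumerate}}
\end{prop}
\begin{proof}
Let~$U$ be a solution independent of~$x_3$, with~$\|U_0\|_{\cV}\leq M$, and let~$\Omega\eqdefa\curl U$. In this proof, Lebesgue norms are taken on~$\R^2$.

By~\eqref{vorticity} and~\eqref{mass}, the function~$\Omega^3$ is the solution described in Theorem~\ref{ggthm}. So~$U^h$ is determined by~$U_0$, and~$\|\Omega^3(t)\|_{L^1}\leq M$. Let~$S(t,s)$, for~$0<s<t$, be the evolution operator of~$\partial_t+U^h\cdot\nabla-\Delta$. As the drift is divergence free, Nash's argument~\cite{nash} gives
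$$
\|S(t,s)f\|_{L^q}\leq C(t-s)^{\frac1q-\frac1p}\|f\|_{L^p}\quad\mbox{for}\quad1\leq p\leq q\leq\infty,
$$
with a universal constant. Hence~$\|\Omega^3(t)\|_{L^\infty}\leq CM/t$, and the Biot-Savart law yields
\begin{equation}\label{lq}
\|U^h(t)\|_{L^q}\leq CMt^{\frac1q-\frac12}\quad\mbox{for}\quad q\in\{4,\infty\}.
\end{equation}
The third component satisfies~$U^3(t)=S(t,s)U^3(s)$. By Duhamel's formula, \eqref{sobolev} and~\eqref{lq},
$$
\|U^3(s)-e^{s\Delta}U_0^3\|_{L^{\frac43}}\leq C\int_0^s(s-\sigma)^{-\frac12}\|U^h(\sigma)\|_{L^4}\|U^3(\sigma)\|_{L^2}\,d\sigma\leq CM\|U\|_{E_T}\,s^{\frac14}.
$$
Therefore~$U^3(t)$ is the limit in~$L^4\cap L^\infty$ of~$S(t,s)e^{s\Delta}U_0^3$ as~$s\to0$. This shows that~$U^3$ is determined by~$U_0$ and that it also satisfies~\eqref{lq}.

We have proved uniqueness among solutions which are invariant in a given direction. If two solutions with the same data are invariant in independent directions, then the data vanish, and so do both solutions. The first statement follows.

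Let us now bound~$U$ in~$E_T$ in terms of~$M$ only. By~\eqref{lq} and~\eqref{smoothing}, we have~$\|U\|_{Y_T}\leq CM$ and~$\|\Omega(t)\|_{L^\infty}\leq C(M)/t$. The number~$m\eqdefa\sup_t\|\Omega(t)\|_{L^1}$ is finite, and~\eqref{vorticity} gives
$$
m\leq M+C\sup_t\int_0^t(t-s)^{-\frac12}\|U(s)\|_{L^4}\|\Omega(s)\|_{L^{\frac43}}\,ds\leq M+C(M)\,m^{\frac34}.
$$
Thus~$\|U\|_{E_T}\leq C(M)$.

Suppose that~\eqref{pointwise2d} fails for every constant. After a rotation and a zoom, we have solutions~$U_n$ which are independent of~$x_3$, are bounded in~$E_1$ and satisfy
$$
|U_n(1,0)|>\eta+n\,\bigl(e^{\Delta}|\curl U_{n,0}|\bigr)(0)\,.
$$
The left-hand side is bounded, so~$U_{n,0}$ tends weakly to zero. Lemma~\ref{compact} provides a two-dimensional solution with zero data such that~$|U(1,0)|\geq\eta$. This contradicts the first statement.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}
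We first treat smooth data by a continuity argument, with bounds depending only on~$M$, and then pass to the limit.

\subsection{Smooth data, and statement of two lemmas}\label{smoothdata}
Besides~$\|\cdot\|_{\cM}$ we shall follow the norm
$$
\|\mu\|_*\eqdefa\int_{\R^3}e^{|x|}\,d|\mu|(x),
$$
which is needed only for the third part of Theorem~\ref{filaments}. There is a universal constant~$C_*$ such that each of these two norms, denoted by~$\mathcal N$, satisfies
\begin{equation}\label{cstar}
\mathcal N(e^{t\Delta}f)\leq C_*\,\mathcal N(f)\quad\mbox{and}\quad\mathcal N(e^{t\Delta}\curl f)\leq C_*\,t^{-\frac12}\mathcal N(f)\,.
\end{equation}
This holds for all~$t>0$ in the case of~$\|\cdot\|_{\cM}$, and for~$t\leq1$ in the case of~$\|\cdot\|_*$. We fix
$$
\eta\eqdefa(2\pi C_*)^{-1}.
$$

We say that~$u_0\in\cV$ is \emph{smooth} if it is bounded together with all its derivatives. It then generates a maximal bounded mild solution~$u$ on some interval~$[0,T^*[$, and~$\|u(t)\|_{L^\infty}$ is unbounded if~$T^*$ is finite. Let us check that~$u$ belongs to~$E_{t_1}$ for every~$t_1<T^*$. We regard~\eqref{vorticity} as a linear equation for~$\omega$ with a bounded coefficient. Its Picard iterates converge both in~$L^\infty$ and for~$\|\cdot\|_{\cM}$, so~$\|\omega(t)\|_{\cM}$ is bounded on~$[0,t_1]$. The same is true of~$\|\omega(t)\|_*$ if~$\|\omega_0\|_*$ is finite. The difference between~$u(t)$ and the Biot-Savart field of~$\omega(t)$ is bounded and harmonic, hence constant. This constant is zero, because Duhamel's formula and~\eqref{heat} show that~$e^{\sigma\Delta}u(t)$ tends to zero as~$\sigma\to\infty$. So~$u(t)$ belongs to~$\cV$.

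The norm of~$\cV$ involves all scales at once, and cannot be recovered from a local limit. The first lemma (proved in Paragraph~\ref{proofbound}) deduces a bound on that norm from a pointwise inequality.

\begin{lemma}\label{bound}
{\sl For any~$M>0$ and~$K>0$ there is a constant~$A(M,K)$ with the following property. Let~$u_0$ be smooth with~$\|u_0\|_{\cV}\leq M$, let~$t_1<T^*$, and assume that
\begin{equation}\label{pointwise}
t^{\frac12}|u(t,x)|\leq\eta+K\,t\,\bigl(e^{t\Delta}|\omega_0|\bigr)(x)\quad\mbox{on}\quad]0,t_1]\times\R^3.
\end{equation}
Then~$\|u\|_{E_{t_1}}\leq A(M,K)$, and~$\|\omega(t)\|_*\leq A(M,K)\|\omega_0\|_*$ for~$t\leq\min(1,t_1)$.}
\end{lemma}

The second lemma (proved in Paragraph~\ref{proofstability}) says that almost two-dimensional solutions are stable, whatever their size.

\begin{lemma}\label{stability}
{\sl For any~$A>0$ there are positive constants~$\delta(A)$ and~$C(A)$ with the following property. If~$T\in\,]0,\infty]$ and if~$u$ and~$u'$ are solutions satisfying~\eqref{class} with~$\delta=\delta(A)$, then
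$$
\|u-u'\|_{Y_T}\leq C(A)\,\|e^{t\Delta}(u_0-u_0')\|_{Y_T}\,.
$$}
\end{lemma}

\begin{rmk}\label{rigidity}
{\rm If such a solution has two-dimensional initial data, then it is two-dimensional. Indeed, it suffices to take for~$u'$ the translates of~$u$ in the direction of invariance of~$u_0$.}
\end{rmk}

\subsection{The continuity argument and end of the proof of Theorem~\ref{main}}
Given~$M$, we choose successively
$$
K\eqdefa K(M,\eta/2),\qquad A\eqdefa A(M,K)\qquad\mbox{and}\qquad\delta\eqdefa\delta(A),
$$
as in Proposition~\ref{twod}, Lemma~\ref{bound} and Lemma~\ref{stability}. For smooth data and~$0<t<T^*$, we define
$$
F(t)\eqdefa\sup_{x\in\R^3}\Bigl(t^{\frac12}|u(t,x)|-K\,t\,\bigl(e^{t\Delta}|\omega_0|\bigr)(x)\Bigr)\quad\mbox{and}\quad H(t)\eqdefa\sup_{x\in\R^3}\beta(u;t,x)\,.
$$
These two functions are continuous and tend to zero with~$t$. We claim that there is~$\e>0$, depending only on~$M$, such that for all~$T$ and all smooth data satisfying~\eqref{hyp},
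\begin{equation}\label{claim}
F(t)<\eta\quad\mbox{and}\quad H(t)<\delta\quad\mbox{for}\quad0<t<\min(T,T^*)\,.
\end{equation}

Suppose not. For each~$n$ we then have a counterexample~$u_n$ with~$\e=1/n$. Let~$t_n$ be the first time at which one of the inequalities in~\eqref{claim} becomes an equality. Let~$x_n$ be a point where the corresponding supremum is attained up to~$1/n$. After a zoom at~$(t_n,x_n)$, Inequality~\eqref{pointwise} holds with~$t_1=1$. Lemma~\ref{bound} applies, and we have
$$
\|u_n\|_{E_1}\leq A,\qquad\beta_1(u_n)\leq\delta\qquad\mbox{and}\qquad\beta(e^{t\Delta}u_{n,0};1,0)\leq\frac1n\,\cdotp
$$
Moreover, one of the two following inequalities holds:
\begin{equation}\label{alternative}
|u_n(1,0)|-K\bigl(e^\Delta|\omega_{n,0}|\bigr)(0)\geq\eta-\frac1n\qquad\mbox{or}\qquad\beta(u_n;1,0)\geq\delta-\frac1n\,\cdotp
\end{equation}

Let~$u$ be a limit given by Lemma~\ref{compact}. It satisfies~\eqref{class} with~$T=1$. Its data satisfy~$\|u_0\|_{\cV}\leq M$ and~$\beta(e^{t\Delta}u_0;1,0)=0$. The latter means that~$(\theta\cdot\nabla)e^\Delta u_0$ vanishes identically for some~$\theta$. As~$e^\Delta$ is one-to-one on~$\mathcal S'$, the field~$u_0$ is two-dimensional. By Remark~\ref{rigidity}, so is~$u$.

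It follows that~$\beta(u_n;1,0)$ tends to~$\beta(u;1,0)=0$. On the other hand, the lower semicontinuity of the total variation and Proposition~\ref{twod} give
$$
\limsup_{n\to\infty}\Bigl(|u_n(1,0)|-K\bigl(e^\Delta|\omega_{n,0}|\bigr)(0)\Bigr)\leq|u(1,0)|-K\bigl(e^\Delta|\omega_0|\bigr)(0)\leq\frac\eta2\,\cdotp
$$
So both inequalities in~\eqref{alternative} fail for large~$n$, and~\eqref{claim} is proved. In view of Lemma~\ref{bound}, it implies that~$T^*\geq T$ and that~\eqref{class} holds.

Now let~$u_0$ be any field satisfying~\eqref{hyp}. For small~$\tau>0$, the field~$e^{\tau\Delta}u_0$ is smooth and its norm in~$\cV$ is at most~$M$. Since~$t\,e^{-|x-y|^2/t}$ increases with~$t$, we have
$$
\beta(e^{t\Delta}e^{\tau\Delta}u_0;t,x)\leq\beta(e^{t\Delta}u_0;t+\tau,x)\,.
$$
Hence~$e^{\tau\Delta}u_0$ satisfies~\eqref{hyp} with~$T-\tau$ instead of~$T$, and generates a solution satisfying~\eqref{class} on~$]0,T-\tau[$. We let~$\tau$ tend to zero. Lemma~\ref{compact}, applied on each~$]0,T']$ with~$T'<T$, and a diagonal extraction give a solution with data~$u_0$ which satisfies~\eqref{class}. Uniqueness and the Lipschitz estimate are given by Lemma~\ref{stability}. Theorem~\ref{main} is proved. \qed

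\medskip
By Lemma~\ref{bound}, \eqref{cstar} and Fatou's lemma, this solution also satisfies
\begin{equation}\label{weighted}
\|\omega(t)\|_*\leq C_*A\|\omega_0\|_*\quad\mbox{for}\quad0<t<\min(1,T)\,.
\end{equation}

\subsection{Proof of the bound on the vorticity (Lemma~\ref{bound})}\label{proofbound}
From~\eqref{pointwise} and~\eqref{heat} we get~$\|u\|_{Y_{t_1}}\leq\eta+CKM$. By~\eqref{smoothing}, there is a constant~$C_1$, depending only on~$M$ and~$K$, such that~$\|\omega(s)\|_{L^\infty}\leq C_1/s$. Using~\eqref{pointwise} once more, we obtain the pointwise inequality
$$
|(u\times\omega)(s)|\leq s^{-\frac12}\bigl(\eta\,|\omega(s)|+KC_1\,e^{s\Delta}|\omega_0|\bigr).
$$
Note that the large constant multiplies only a term which is determined by the data. Let~$\mathcal N$ be one of our two norms, and let~$\Sigma$ be the supremum of~$\mathcal N(\omega(t))$ over the time interval under consideration. We saw that~$\Sigma$ is finite if~$\mathcal N(\omega_0)$ is. Since~$\int_0^t(t-s)^{-\frac12}s^{-\frac12}ds=\pi$, we deduce from~\eqref{vorticity} and~\eqref{cstar} that
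$$
\Sigma\leq C_*\,\mathcal N(\omega_0)+\pi C_*\bigl(\eta\,\Sigma+KC_1C_*\,\mathcal N(\omega_0)\bigr).
$$
As~$\pi C_*\eta=1/2$, the lemma follows. \qed

\subsection{Proof of the stability estimate (Lemma~\ref{stability})}\label{proofstability}
We need the following linear result, whose proof is given in Section~\ref{linear}.

\begin{prop}\label{liouville}
{\sl Let~$U$ be a two-dimensional solution on~$]0,1[$. If~$w\in Y_1$ satisfies~$w=2\cB(U,w)$, then~$w=0$.}
\end{prop}

Suppose that the lemma fails for some~$A$. Then there are solutions~$u_n$ and~$u_n'$ on intervals~$]0,T_n[$, satisfying~\eqref{class} with~$\delta=1/n$, such that
$$
a_n\eqdefa\|u_n-u_n'\|_{Y_{T_n}}>n\,\|e^{t\Delta}(u_{n,0}-u_{n,0}')\|_{Y_{T_n}}\,.
$$
Let~$w_n\eqdefa(u_n-u_n')/a_n$. After a zoom, we may assume that~$T_n>1$ and~$|w_n(1,0)|\geq1/2$. We have~$\|w_n\|_{Y_1}\leq1$ and
$$
w_n=e^{t\Delta}w_{0,n}+\cB(u_n+u_n',w_n)\quad\mbox{with}\quad\|e^{t\Delta}w_{0,n}\|_{Y_1}\leq\frac1n\,\cdotp
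$$
Lemma~\ref{compact} provides limits~$U$, $U'$ and~$w$ such that
$$
w=\cB(U+U',w),\qquad|w(1,0)|\geq\frac12\qquad\mbox{and}\qquad\beta_1(U)=\beta_1(U')=0\,.
$$
Since~$a_n\leq2A$, the solutions~$U$ and~$U'$ have the same initial data.

For each~$t>0$, the field~$U(t)$ is invariant in some direction~$\theta(t)$. By uniqueness of bounded mild solutions, this invariance persists at later times. Hence~$U$ is invariant, at all times, in any direction which is a limit point of~$\theta(t)$ as~$t\to0$. So~$U$ is two-dimensional, and the same holds for~$U'$. Proposition~\ref{twod} gives~$U=U'$, and then Proposition~\ref{liouville} gives~$w=0$. This is a contradiction. \qed

\section{Proof of Theorems~\ref{filaments} and~\ref{cone}}\label{applications}
To check~\eqref{hyp} we use the following criterion.

\begin{lemma}\label{criterion}
{\sl Let~$(u_{n,0})$ be bounded in~$\cV$ and let~$T_n\in\,]0,\infty]$. Assume that for any choice of~$t_n<T_n$ and~$x_n\in\R^3$, all the weak limit points of the zooms of~$u_{n,0}$ at~$(t_n,x_n)$ are two-dimensional. Then~$\beta_{T_n}(e^{t\Delta}u_{n,0})$ tends to zero.}
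\end{lemma}
\begin{proof}
If~$v_n$ denotes the zoom, then~$\beta(e^{t\Delta}u_{n,0};t_n,x_n)=\beta(e^{t\Delta}v_n;1,0)$. Along any subsequence on which~$v_n$ converges weakly to some~$v$, this tends to~$\beta(e^{t\Delta}v;1,0)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{cone}}
Consider a sequence of data satisfying one of the two assumptions with~$\kappa=1/n$. Both assumptions are preserved by zooms. Let~$v$ be a weak limit point of zooms. In the first case, the bounded field~$e^\Delta v$ has its spectrum in~$\{\xi_3=0\}$, so it does not depend on~$x_3$, and neither does~$v$. In the second case, the measure~$\curl v$ is vertical and divergence free, hence independent of~$x_3$. We conclude by Lemma~\ref{criterion} and Theorem~\ref{main} with~$T=\infty$. \qed

\subsection{Infinite filaments}
A zoom transforms a filament into the filament of the same circulation carried by the translated and dilated curve. In particular it preserves~\eqref{chordarc}. If~$\kappa\leq1/2$, the set of parameters~$s$ such that~$\gamma(s)$ lies in a given ball of radius~$r$ has diameter at most~$4r$. So~$\|u_0\|_{\cV}\leq4|\Gamma|$.

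Let~$\gamma_n$ satisfy~\eqref{chordarc} with~$\kappa=1/n$. Up to extraction, there are two cases. Either the curves leave every compact set, and the filaments tend weakly to zero. Or, after a shift of the parameter, $\gamma_n$ converges locally uniformly to an isometric embedding of~$\R$, that is to a straight line. In that case~$\gamma_n'$ converges weakly-$*$ in~$L^\infty$, and by~\eqref{chordarc} only a bounded range of parameters is sent into a given compact set. The filaments therefore tend weakly to a straight filament.

In both cases the limit is two-dimensional. Lemma~\ref{criterion} and Theorem~\ref{main} give the first part of Theorem~\ref{filaments}.

\subsection{Closed filaments}
Let~$d$ be the distance on the circle of parameters of~$\gamma_0$. There is~$c>0$ such that~$|\gamma_0(s)-\gamma_0(s')|\geq2c\,d(s,s')$. If~$\|\gamma-\gamma_0\|_{W^{1,\infty}}\leq c$, then
\begin{equation}\label{bilip}
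|\gamma(s)-\gamma(s')|\geq c\,d(s,s')\,.
\end{equation}
The corresponding filaments are thus bounded in~$\cV$ by some number~$M$. We use the constants of Theorem~\ref{main} associated with this~$M$.

Let~$\gamma_n$ tend to~$\gamma_0$ in~$W^{1,\infty}$, let~$t_n$ tend to zero and let~$x_n$ be arbitrary. If the curves~$(\gamma_n-x_n)/\sqrt{t_n}$ do not leave every compact set, then up to extraction there are parameters~$s_n\to s_\infty$ such that~$(\gamma_n(s_n)-x_n)/\sqrt{t_n}$ tends to some point~$y$. As~$\gamma_0'$ is continuous,
$$
\frac{\gamma_n(s_n+\sqrt{t_n}\,\sigma)-x_n}{\sqrt{t_n}}\longrightarrow y+\sigma\gamma_0'(s_\infty)\quad\mbox{in}\quad W^{1,\infty}_{\rm loc}(\R)\,.
$$
In view of~\eqref{bilip}, every weak limit point of the zooms is therefore either zero or a straight filament. By Lemma~\ref{criterion}, the quantity~$\beta_T(e^{t\Delta}u_0)$ tends to zero as~$(\kappa,T)$ tends to~$(0,0)$, uniformly over the curves such that~$\|\gamma-\gamma_0\|_{W^{1,\infty}}\leq\kappa$. Theorem~\ref{main} then gives existence on some interval~$]0,T[$, and we may take~$T\leq1$.

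Let us prove~\eqref{profile} for~$\gamma=\gamma_0$. Consider zooms of the solution at points~$(t_n,x_n)$ with~$t_n\to0$, and a limit~$U$ given by Lemma~\ref{compact}. It satisfies~\eqref{class}, and~$U_0$ is zero or a straight filament. By Remark~\ref{rigidity}, Proposition~\ref{twod} and~\eqref{oseen}, we have~$U=e^{t\Delta}U_0$. Evaluating at~$(1,0)$ gives~\eqref{profile}.

Now let~$u$ and~$u'$ be two solutions satisfying~\eqref{profile}, and let~$A'$ bound their norms in~$E_T$. We interpolate~\eqref{profile} with the bounds~\eqref{heat} and~\eqref{smoothing} on second derivatives. This shows that~$t\|\nabla(u(t)-e^{t\Delta}u_0)\|_{L^\infty}$ tends to zero with~$t$, and similarly for~$u'$. Since~$\beta_\tau(e^{t\Delta}u_0)$ tends to zero with~$\tau$, both~$\beta_\tau(u)$ and~$\beta_\tau(u')$ are less than~$\delta(A')$ for small~$\tau$. By Lemma~\ref{stability}, the two solutions coincide on~$]0,\tau[$, hence on~$]0,T[$. This proves the second part of Theorem~\ref{filaments}.

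\subsection{Vortex rings}
Let~$\cG$ be the set of divergence free fields of~$\dot H^{\frac12}(\R^3)$ whose Fujita-Kato solution is global. We use two classical facts. The set~$\cG$ is open in~$\dot H^{\frac12}$, by~\cite{gip}. It contains every divergence free field of~$H^2(\R^3)$ which is axisymmetric without swirl, by~\cite{lady} and~\cite{uy} (see~\cite{lmnp} for this formulation).

Let~$\gamma_0$ be a circle. If the third part of Theorem~\ref{filaments} were false, there would be curves~$\gamma_n$, tending to~$\gamma_0$ in~$W^{1,\infty}$, such that none of the solutions~$u_n$ constructed above on~$]0,T[$ extends globally. By Lemma~\ref{compact}, we may assume that~$u_n$ converges to a solution~$u$. This solution satisfies~\eqref{class}, and its initial data is the circular filament.

That initial velocity is invariant under the rotations about the axis of the circle, and under the reflections in planes containing this axis. By uniqueness the same is true of~$u$, which is therefore axisymmetric without swirl.

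Let~$t_0\eqdefa T/2$. By~\eqref{weighted} and~\eqref{smoothing}, the vorticity~$\omega(t_0)$ is integrable and bounded together with its derivatives. So it belongs to~$L^{\frac65}\cap H^1$, and~$u(t_0)$ belongs to~$H^2$, hence to~$\cG$. The same bounds hold uniformly for~$\omega_n(t_0)$, which converges locally uniformly to~$\omega(t_0)$. Thanks to the weight in~\eqref{weighted}, the convergence holds in~$L^{\frac32}$, which embeds in~$\dot H^{-\frac12}$. So~$u_n(t_0)$ tends to~$u(t_0)$ in~$\dot H^{\frac12}$, and belongs to~$\cG$ for large~$n$.

The Fujita-Kato solution issued from~$u_n(t_0)$ is then a global, bounded mild solution which extends~$u_n$. By Paragraph~\ref{smoothdata}, the extension belongs to~$E_{T'}$ for every finite~$T'$. This contradiction ends the proof of Theorem~\ref{filaments}. \qed

\section{Uniqueness for the linearized equation}\label{linear}
It remains to prove Proposition~\ref{liouville}. We may assume that~$U$ is independent of~$x_3$. The proof rests on an observation which is also central in~\cite{bgh}: the linearized equation preserves vertical frequencies, and a fixed vertical frequency is negligible at scale~$\sqrt t$ as~$t\to0$. This reduces Proposition~\ref{liouville} to the following particular case.

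\begin{prop}\label{planar}
{\sl Let~$U$ be the Lamb-Oseen vortex~\eqref{oseen}, with any~$\Gamma\in\R$. If~$w\in Y_1$ is independent of~$x_3$ and satisfies~$w=2\cB(U,w)$, then~$w=0$.}
\end{prop}

\subsection{Reduction to Proposition~\ref{planar}}
Convolution in the variable~$x_3$ commutes with the map~$w\mapsto\cB(U,w)$. We may therefore assume that the spectrum of~$w$ lies in~$\{|\xi_3|\leq\lambda\}$ for some~$\lambda$. Bernstein's inequality then gives
\begin{equation}\label{bernstein}
\|\partial_3w(t)\|_{L^\infty}\leq C\lambda\|w(t)\|_{L^\infty}\,.
\end{equation}
Suppose that~$w\neq0$. Since~$U$ is bounded away from~$t=0$, Gronwall's lemma shows that~$w$ cannot vanish on an interval~$]0,\tau]$. So the numbers~$a_n\eqdefa\|w\|_{Y_{1/n}}$ are positive. We choose~$t_n<1/n$ and~$x_n$ such that~$\sqrt{t_n}\,|w(t_n,x_n)|\geq a_n/2$, and we denote by~$U_n$ and~$w_n$ the zooms of~$U$ and~$w/a_n$ at~$(t_n,x_n)$. Then
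$$
w_n=2\cB(U_n,w_n),\qquad\|w_n\|_{Y_1}\leq1\qquad\mbox{and}\qquad|w_n(1,0)|\geq\frac12\,\cdotp
$$
By~\eqref{bernstein}, we also have~$\|\partial_3w_n\|_{Y_1}\leq C\lambda\sqrt{t_n}$. Lemma~\ref{compact} provides limits~$U_\infty$ and~$w_\infty\neq0$, both independent of~$x_3$, such that~$w_\infty=2\cB(U_\infty,w_\infty)$.

Let us identify~$U_\infty$. We write~$\curl U_0=\mu\otimes dx_3$, where~$\mu$ is a finite measure on~$\R^2$. The initial vorticity of~$U_n$ is~$\mu_n\otimes dx_3$, with
$$
\mu_n(D)\eqdefa\mu(x_{n,h}+\sqrt{t_n}\,D)\,.
$$
Up to extraction, either~$x_{n,h}$ goes to infinity, in which case~$\mu_n$ tends to zero on compact sets, or it converges to some point~$\overline x$. In the second case only the atom of~$\mu$ at~$\overline x$ can contribute to the limit, because~$|\mu|(B(\overline x,r)\setminus\{\overline x\})$ tends to zero with~$r$. In all cases the limit of~$\mu_n$ is of the form~$a\delta_y$, with~$a\in\R^3$ and~$y\in\R^2$. The divergence free condition forces~$a^h=0$.

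By Proposition~\ref{twod}, the field~$U_\infty$ is therefore a translate of the vortex~\eqref{oseen} with~$\Gamma=a^3$. Proposition~\ref{planar} gives~$w_\infty=0$, which is a contradiction. \qed

\subsection{Proof of Proposition~\ref{planar}}
From now on the space variable lies in~$\R^2$. We first show that~$w$ decays at infinity, then that its vorticity has Gaussian decay. We conclude with the weighted energy identity of Th.~Gallay and C.~E.~Wayne~\cite{gw}.

\medskip
$\bullet$ \emph{Algebraic decay.} On fields independent of~$x_3$, the operator~$e^{t\Delta}\mathbb P\dive$ has a kernel bounded by~$C(\sqrt t+|x|)^{-3}$. For~$b\in\{1,2,3\}$, we claim that
\begin{equation}\label{convolution}
\int_0^t\!\!\int_{\R^2}\bigl(\sqrt{t-s}+|x-y|\bigr)^{-3}\,s^{-1}\Bigl\langle\frac y{\sqrt s}\Bigr\rangle^{-b}dy\,ds\leq C\,t^{-\frac12}\Bigl\langle\frac x{\sqrt t}\Bigr\rangle^{-b}.
\end{equation}
By scaling we may take~$t=1$. For~$s\geq1/2$, we separate the regions~$|y|\leq|x|/2$ and~$|y|\geq|x|/2$, and find that the inner integral is at most~$C(1-s)^{-\frac12}\langle x\rangle^{-b}$. For~$s\leq1/2$, the first factor is at most~$C\langle x-y\rangle^{-3}$. The function
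$$
g(y)\eqdefa\int_0^{1/2}s^{-1}\langle y/\sqrt s\rangle^{-b}\,ds
$$
is bounded by~$C|y|^{-b}$ for~$|y|\geq1$ and by~$C(1+|\log|y||)$ for~$|y|\leq1$. The same separation gives~$\langle\cdot\rangle^{-3}*g\leq C\langle\cdot\rangle^{-b}$, and~\eqref{convolution} follows.

We have~$|U(t,x)|\leq Ct^{-\frac12}\langle x/\sqrt t\rangle^{-1}$ and~$|w(t,x)|\leq Ct^{-\frac12}$. Applying~\eqref{convolution} to the equation~$w=2\cB(U,w)$ with~$b=1$, $2$ and~$3$ in turn, we obtain
\begin{equation}\label{decay}
|w(t,x)|\leq C\,t^{-\frac12}\langle x/\sqrt t\rangle^{-3}.
\end{equation}
In particular~$\|w(t)\|_{L^1}\leq C\sqrt t$. The third component solves~$\partial_tw^3+U^h\cdot\nabla w^3=\Delta w^3$, so its~$L^1$ norm does not increase. Hence~$w^3=0$.

\medskip
$\bullet$ \emph{Gaussian decay.} We introduce the variables~$\tau=\log t<0$ and~$\xi=x/\sqrt t$, and set
$$
w^h(t,x)=t^{-\frac12}V(\tau,\xi),\qquad Z\eqdefa\partial_1V^2-\partial_2V^1\qquad\mbox{and}\qquad G(\xi)\eqdefa\frac1{4\pi}e^{-|\xi|^2/4}.
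$$
The field~$V$ is divergence free, and the linearized vorticity equation reads
\begin{equation}\label{eqZ}
\partial_\tau Z+\Gamma v^G\cdot\nabla Z-\cL Z=-\Gamma\,V\cdot\nabla G\quad\mbox{with}\quad\cL\eqdefa\Delta+\frac\xi2\cdot\nabla+1\,.
\end{equation}
All the bounds below are uniform in~$\tau$. By~\eqref{smoothing}, all the derivatives of~$V$ are bounded, and by~\eqref{decay} we have~$|V|\leq C\langle\xi\rangle^{-3}$. On any ball~$B$ of radius one, we have the interpolation inequality
\begin{equation}\label{interpolation}
\|\nabla^jf\|_{L^\infty(B)}\leq C_k\|f\|_{L^\infty(B)}^{1-\frac jk}\|f\|_{C^k(B)}^{\frac jk}\quad\mbox{for}\quad0\leq j\leq k\,.
\end{equation}
Taking~$j=1$ and~$k=6$, we get~$|Z|\leq C\langle\xi\rangle^{-\frac52}$. Moreover~$Z$ has zero integral.

We now use a barrier in the region~$|\xi|\geq8$. There we have
$$
\cL\,e^{-|\xi|^2/5}=\Bigl(\frac15-\frac{|\xi|^2}{25}\Bigr)e^{-|\xi|^2/5}\leq-e^{-|\xi|^2/5}
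$$
and
$$
\cL\,|\xi|^{-\frac52}=\Bigl(\frac{25}{4|\xi|^2}-\frac14\Bigr)|\xi|^{-\frac52}\leq-\frac18|\xi|^{-\frac52}.
$$
Given~$\tau_0<0$, we define
$$
\Phi(\tau,\xi)\eqdefa C_0\bigl(e^{-|\xi|^2/5}+e^{-(\tau-\tau_0)/8}|\xi|^{-\frac52}\bigr).
$$
This function is radial, so~$v^G\cdot\nabla\Phi=0$. If~$C_0$ is large enough, independently of~$\tau_0$, then
$$
\partial_\tau\Phi+\Gamma v^G\cdot\nabla\Phi-\cL\Phi\geq C_0\,e^{-|\xi|^2/5}\geq|\Gamma\,V\cdot\nabla G|\quad\mbox{for}\quad|\xi|\geq8,
$$
and~$|Z|\leq\Phi$ on the parabolic boundary of the region~$\{\tau\geq\tau_0,\ |\xi|\geq8\}$. Both~$Z$ and~$\Phi$ tend to zero as~$|\xi|\to\infty$, uniformly in that region. The maximum principle, applied to~$e^{-2\tau}(\pm Z-\Phi)$, gives~$|Z|\leq\Phi$ there. Letting~$\tau_0$ tend to~$-\infty$, we find that~$|Z|\leq Ce^{-|\xi|^2/5}$ everywhere. By~\eqref{interpolation} with~$k$ large, we infer that
\begin{equation}\label{gaussian}
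|Z|+|\nabla Z|+|\nabla^2Z|\leq Ce^{-|\xi|^2/6}.
\end{equation}

\medskip
$\bullet$ \emph{The energy estimate.} By~\eqref{gaussian}, the function
$$
\mathcal E(\tau)\eqdefa\int_{\R^2}\frac{Z^2}G\,d\xi
$$
is bounded on~$]-\infty,0[$, and the integrations by parts below are justified. We multiply~\eqref{eqZ} by~$Z/G$ and integrate. The transport term vanishes, because~$v^G/G$ is divergence free. As~$\nabla G=-\xi G/2$, the right-hand side contributes a multiple of~$\int Z\,V\cdot\xi\,d\xi$. The identity~$ZV^\perp=\dive(V\otimes V)-\nabla|V|^2/2$ gives
$$
\int_{\R^2}Z\,V\cdot\xi\,d\xi=\int_{\R^2}Z\,V^\perp\cdot\xi^\perp\,d\xi=-\int_{\R^2}(V\otimes V):\nabla\xi^\perp\,d\xi=0,
$$
since the matrix~$\nabla\xi^\perp$ is antisymmetric. So both terms containing~$\Gamma$ disappear.

Finally, write~$Z=Gh$. Then~$\cL Z=\dive(G\nabla h)$ and~$\int hG\,d\xi=0$. The Poincar\'e inequality for the Gaussian measure~$G\,d\xi$ yields
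$$
\frac12\mathcal E'(\tau)=-\int_{\R^2}|\nabla h|^2G\,d\xi\leq-\frac12\int_{\R^2}h^2G\,d\xi=-\frac12\mathcal E(\tau)\,.
$$
Thus~$\mathcal E(\tau)\leq e^{-(\tau-\tau_0)}\mathcal E(\tau_0)$ for all~$\tau_0<\tau$. Letting~$\tau_0$ tend to~$-\infty$ gives~$Z=0$. The field~$V$ is then harmonic and tends to zero at infinity, so it vanishes. Proposition~\ref{planar} is proved. \qed

\end{document}
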